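\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,microtype}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\im}{Im}

\title[Triple points and Euler characteristic]{Triple points and Euler characteristic of real algebraic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the Petrovsky--Oleinik upper bound for the Euler characteristic of real algebraic surfaces in projective three-space is asymptotically sharp: in degree $d$, the maximum is $\frac23d^3-O(d^{5/2})$. The construction is analogous to Baader, Feller, Lewark and Zentner's technique of sliding twists along pairs of strands. It also yields the asymptotic maximum for surfaces in every nonsingular real projective threefold with real points.
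\end{abstract}

\maketitle

\section{Introduction}

The real part $\R X$ of a nonsingular real surface $X\subset\PP^3$ of degree $d$ satisfies the inequalities
\begin{equation}\label{eq:PO}
2-h(d)\leq\chi(\R X)\leq h(d),\qquad\text{where }h(d)=\frac{2d^3-6d^2+7d}{3},
\end{equation}
proved by Petrovsky and Oleinik in 1949~\cite{PO}. Their sharpness is a classical question in the circle of Hilbert's sixteenth problem (see~\cite{DK} for a survey of the subject). Viro showed that the lower bound is attained in every degree~\cite{V}. The upper bound is attained for $d=1,2,4$, but not for $d=3$. To our knowledge, it has remained open whether even its leading term is correct. We show that it is. Below, $b_1$ denotes the first Betti number with coefficients in $\mathbb{Z}/2$.

\begin{theorem}\label{thm:main}
For every $d\geq1$, there is a nonsingular real surface $X\subset\PP^3$ of degree $d$ with
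\[
\chi(\R X)\geq\frac23d^3-16d^{5/2}\qquad\text{and}\qquad b_1(\R X)\leq 11d^{5/2}.
\]
In particular, the ratio between the largest Euler characteristic in degree $d$ and the bound $h(d)$ converges to one.
\end{theorem}

The best earlier leading coefficient that we know of is $\frac12$. It comes from the surfaces with $\frac38d^3-o(d^3)$ components due to Bihan and Brugall\'e~\cite{Bi,Br}, since the total Betti number of $\R X$ is at most $d^3+O(d^2)$. Our surfaces have fewer components, but far fewer handles. They consist of $\frac13d^3+O(d^{5/2})$ spheres and $O(d^{5/2})$ other components.

We obtain these surfaces by smoothing singular ones. Let $f\in\R[x,y,z]$, and call the planes $z=\text{const}$ horizontal. A point $p\in\R^3$ on the plane $z=0$ is a \emph{solitary crossing} of $f$ if
\[f=\pm(u^2+v^2)\]
in some real analytic coordinates $(u,v,z)$ centred at $p$. Thus two complex conjugate sheets of the surface $f=0$ cross along a real curve through~$p$. A point $p\in\R^3$ off the plane $z=0$ is a \emph{real triple point} of $f$ if
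\[f=uvw\]
in some real analytic coordinates $(u,v,w)$ centred at $p$, none of whose three axes has a horizontal tangent at $p$.

A generic union of $d$ planes has $\binom d2$ double lines and $\binom d3$ triple points. If the planes are real, then all triple points are real, and there are no solitary crossings. The following result shows that, up to lower order terms, one can keep these triple points and have all $\binom d2$ crossings solitary as well.

\begin{proposition}\label{prop:singular}
For every integer $k\geq3$, there is a polynomial $f\in\R[x,y,z]$ of degree at most $k^2$ that has at least
\begin{enumerate}
\item[\emph{(i)}] $\frac12k(k-1)(k^2-2)$ solitary crossings, and
\item[\emph{(ii)}] $\frac16k(k-1)(k-2)^4$ real triple points.
\end{enumerate}
\end{proposition}

Our strategy has an analogue in the work of Baader, Feller, Lewark and Zentner on the dealternation number of torus links~\cite[Section~3]{BFLZ}. In the torus braid on six strands, the generators $\sigma_1,\sigma_3,\sigma_5$ merely twist pairs of strands. These authors slide such twists along the pairs and collect them in one place. The remainder is essentially a power of one short block, arranged locally to contain few generators of the unfavourable parity.

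The same separation is possible for a smoothing $f=\varepsilon H$. Each node of a horizontal section of $f=0$ gives rise to a pair of branch points for a projection of the smoothed section to a line, and these points braid as the plane moves. Every triple point contributes a block involving three pairs, while every zero of $H$ on the double curve twists a single pair. Varying $H$ slides these twists along the double curve. We collect all of them near the plane $z=0$. There the crossings are solitary, so that a twist contributes $+1$ to the Euler characteristic, instead of $-1$. No theorem of~\cite{BFLZ} is needed, and we phrase the proofs in terms of critical points rather than braids.

The construction takes place in an affine chart, so it can be transferred to other ambient spaces. The general form of the upper bound in~\eqref{eq:PO} is the Comessatti inequality $\chi(\R X)\leq h^{1,1}(X)$, which holds for all nonsingular real projective surfaces (see~\cite[Corollary~2.2]{BDIM}). It is asymptotically sharp in the following generality.

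\begin{theorem}\label{thm:threefold}
Let $Y$ be a nonsingular, geometrically irreducible real projective threefold with $\R Y\neq\emptyset$, and let $L$ be an ample real divisor on $Y$. Then
\[
\lim_{d\to\infty}\ \max_X\frac{\chi(\R X)}{h^{1,1}(X)}=1
\qquad\text{and}\qquad
\lim_{d\to\infty}\ \max_X\frac{\chi(\R X)}{d^3}=\frac23L^3,
\]
where $X$ runs through the nonsingular real surfaces in $|dL|$.
\end{theorem}

Section~\ref{sec:smoothing} relates the singular points of $f$ to the Euler characteristic of a smoothing. Proposition~\ref{prop:singular} and Theorem~\ref{thm:main} are proved in Section~\ref{sec:singular}, and Theorem~\ref{thm:threefold} in Section~\ref{sec:threefold}. In Section~\ref{sec:values}, we discuss two consequences and the questions that remain.

\section{Critical points and Euler characteristic of smoothings}\label{sec:smoothing}

The surfaces of Proposition~\ref{prop:singular} may have further singularities, over which we have no control. We get around this by a counting argument. The number of complex critical points of a pencil is known in advance. Once nearly all of them are located, the others cannot affect the Euler characteristic by much.

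Throughout, a \emph{critical point} of a function on a complex surface $F=0$ is a non-degenerate critical point at which $dF\neq0$. If the function and $F$ are real, then a critical point is \emph{non-real}, or a local \emph{extremum} on the real part, or a \emph{saddle} on the real part. Critical points are simple solutions of the Lagrange equations. Therefore they persist under small real perturbations of $F$ and of the function, and they keep their type.

\begin{lemma}\label{lem:pencil}
Let $X$ be a nonsingular real projective surface with a real Lefschetz pencil. Suppose that the pencil has $N$ critical points, among them at least $a$ extrema and at least $b$ non-real ones. Then
\[
\chi(\R X)\geq 2a+b-N\qquad\text{and}\qquad b_1(\R X)\leq N-a-b+2l,
\]
where $l$ is the number of real components of any nonsingular real member of the pencil.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the real part of the blow-up of $X$ at the base points of the pencil. It is obtained from $\R X$ by adding crosscaps, so $\chi(\R X)\geq\chi(\Sigma)$ and $b_1(\R X)\leq b_1(\Sigma)$. The pencil defines a Morse map $\Sigma\to\R\PP^1$ with at least $a$ extrema and at most $N-a-b$ saddles. By the Poincar\'e--Hopf theorem,
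\[\chi(\Sigma)\geq a-(N-a-b).\]

For the second inequality, cut $\Sigma$ along a regular fibre $\Gamma$, which consists of $l$ circles. Up to homotopy, the result is obtained from $\Gamma$ by attaching one cell for each real critical point, with the $1$--cells corresponding to the saddles. Regluing attaches a copy of $\Gamma\times[0,1]$ along its boundary, which adds $l$ cells of dimension one and $l$ cells of dimension two. Hence $\Sigma$ is homotopy equivalent to a complex with at most $N-a-b+2l$ cells of dimension one.
\end{proof}

The next lemma collects the twists near the plane $z=0$.

\begin{lemma}\label{lem:smoothing}
Let $f\in\R[x,y,z]$ be a polynomial of degree at most $d$ with at least $s$ solitary crossings and at least $t$ real triple points. Then there is a polynomial $F\in\R[x,y,z]$ of degree at most $d$ such that the function $z$ has at least $sd+t$ extrema and at least $2t$ non-real critical points on the surface $\{F=0\}\subset\C^3$.
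\end{lemma}

\begin{proof}
Fix $s$ solitary crossings and $t$ real triple points, and disjoint charts around them as in the definitions. Choose distinct real numbers $z_1,\dots,z_d$ so close to $0$ that the points $(u,v,z)=(0,0,z_j)$ lie in the chart of each of the solitary crossings, and that
\[H(z)=(z-z_1)\cdots(z-z_d)\]
vanishes at none of the triple points. We take $F=f-\varepsilon H$, for small $\varepsilon>0$.

Near a solitary crossing, the surface is given by $\pm(u^2+v^2)=\varepsilon H(z)$. We have $dF\neq0$ at $(0,0,z_j)$, and near this point the surface is a graph
\[
z=z_j\pm\frac{u^2+v^2}{\varepsilon H'(z_j)}+O\bigl((u^2+v^2)^2\bigr).
\]
Thus every solitary crossing yields $d$ extrema.

Now let $p$ be one of the triple points. We replace the coordinate $w$ by $w/H$, which does not change the axes. Since no axis has a horizontal tangent at $p$, we can rescale the three coordinates by real constants so that
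\[
z=z(p)+u+v+w+(\text{terms of order at least two}).
\]
The equation $F=0$ then reads $uvw=c\varepsilon$, for a real constant $c\neq0$. The coordinates extend holomorphically to a neighbourhood of $p$ in $\C^3$, compatibly with complex conjugation. Let $\lambda$ be the real cube root of $c\varepsilon$, and write $(u,v,w)=\lambda(U,V,W)$. The surface becomes $UVW=1$. As $\varepsilon\to0$, the holomorphic function $(z-z(p))/\lambda$ converges to $U+V+W$, uniformly on compact sets.

On the surface $UVW=1$, the function $U+V+W$ has the three critical points $U=V=W=\omega$, where $\omega^3=1$. In the local parametrisation $(U,V,W)=\omega(e^{\alpha},e^{\beta},e^{-\alpha-\beta})$, its Hessian is
\[\omega\begin{pmatrix}2&1\\1&2\end{pmatrix}.\]
So all three points are non-degenerate, and the real one is an extremum. For small $\varepsilon$, every triple point therefore yields one extremum and two non-real critical points of $z$. They converge to $p$ as $\varepsilon\to0$, so all the critical points that we have found are distinct.
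\end{proof}

Over the complex numbers, this count is classical (compare~\cite{CD} for quartics). For a generic union of $d$ planes, it accounts for the entire class of a surface of degree $d$:
\[
\binom d2\cdot d+\binom d3\cdot3=d(d-1)^2.
\]

\section{Solitary crossings and triple points of singular surfaces}\label{sec:singular}

The surface of Proposition~\ref{prop:singular} has $k$ sheets, indexed by the solutions $\tau$ of an equation $\varphi(\tau)=x$. Near $x=0$ all sheets are real, and this is where we place the triple points. For other values of $x$ there are conjugate sheets, and this is where we place the solitary crossings. The latter come from the solitary nodes of the plane curve $\tau\mapsto(\varphi(\tau),\psi(\tau))$ in the following lemma.

Curves of this kind are well known as rational Harnack curves (see~\cite{KO}). Brugall\'e and Labs combined Harnack curves with Chebyshev polynomials in $z$ to construct surfaces with about $\frac14d^3$ solitary points~\cite{BL}. Their construction, which has no triple points, is the closest precedent for our use of solitary crossings.

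\begin{lemma}\label{lem:curve}
Let $k\geq3$ and $\psi(\tau)=(1-\tau)^{k^2}$. There are a monic real polynomial $\varphi$ of degree $k$ with $k$ distinct real roots, and a set $\mathcal N\subset\R^2$ of $\frac12(k-1)(k^2-2)$ points, such that for every $(x_0,c)\in\mathcal N$:
\begin{enumerate}
\item[\emph{(i)}] the roots of $\varphi-x_0$ are simple;
\item[\emph{(ii)}] exactly two of these roots satisfy $\psi(\tau)=c$, and they form a non-real conjugate pair;
\item[\emph{(iii)}] the quotient $\psi'/\varphi'$ is non-real at these two roots.
\end{enumerate}
\end{lemma}

\begin{proof}
We first disregard the condition on the roots of $\varphi$ and take $\varphi=\tau^k$. For positive integers $a,b$ with $ak+b<k^2$, let $\tau_{ab}$ be the apex of the triangle in the upper half plane that has base $[0,1]$, angle $a\pi/k$ at $0$, and angle $b\pi/k^2$ at $1$. The number of these points is
\[
\sum_{a=1}^{k-1}(k^2-ak-1)=\tfrac12(k-1)(k^2-2).
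\]
Both $\varphi(\tau_{ab})$ and $\psi(\tau_{ab})$ are real and non-zero. Let $\mathcal N$ consist of the pairs $(\varphi(\tau_{ab}),\psi(\tau_{ab}))$; then (i) holds. The values $\varphi(\tau)$ and $\psi(\tau)$ determine $|\tau|$ and $|1-\tau|$, and hence determine $\tau$ up to conjugation. This shows that the pairs are distinct, and proves (ii). Property (iii) follows from
\[
\frac{\psi'(\tau)}{\varphi'(\tau)}=k\cdot\frac{\psi(\tau)}{\varphi(\tau)}\cdot\frac{\tau}{\tau-1},
\]
since $\tau/(\tau-1)$ is non-real whenever $\tau$ is.

By (iii), each $\tau_{ab}$ is a non-degenerate zero of the map $(\im\varphi,\im\psi)\colon\C\to\R^2$. It therefore persists if we replace $\varphi$ by
\[(\tau-\eta)(\tau-2\eta)\cdots(\tau-k\eta)\]
with small $\eta>0$. We move the points of $\mathcal N$ accordingly; they stay distinct. The roots of $\varphi-x_0$ move continuously. So they stay simple, the inequality $\psi(\tau)\neq c$ is preserved at the $k-2$ roots outside the distinguished pair, and (iii) is preserved as well.
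\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:singular}]
Take $\varphi$, $\psi$ and $\mathcal N$ from Lemma~\ref{lem:curve}. We make three further choices.

First, let $q$ be a real polynomial of degree $k$ such that $q-c$ has $k$ simple real roots for every $(x_0,c)\in\mathcal N$. A large multiple of any polynomial with $k$ simple real roots will do.

Second, let $\alpha_1,\dots,\alpha_k$ be the roots of $\varphi$, and let $e_1,\dots,e_k$ be the real polynomials of degree $k-1$ with $e_i(\alpha_i)=1$ and $e_i(\alpha_j)=0$ for $j\neq i$.

Third, choose $k(k-2)$ affine planes in $\R^3$ such that any three meet in exactly one point, no four have a common point, and no two meet in a horizontal line. Divide them into $k$ groups of $k-2$ planes. Let $P_i$ be the product of the equations of the planes in the $i$-th group, a polynomial of degree $k-2$.

For parameters $\delta,\rho>0$, we define
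\begin{align*}
S(\tau,y,z)&=\rho\bigl(q(y)-\psi(\tau)\bigr)
+z\sum_{i=1}^k e_i(\tau)\,P_i\Bigl(\frac{\varphi(\tau)}{\delta},\frac y\delta,\frac{z-1}{\delta}\Bigr),\\
f(x,y,z)&=\prod_{\varphi(\tau)=x}S(\tau,y,z).
\end{align*}
The product runs over the $k$ roots of the monic polynomial $\varphi-x$, counted with multiplicity. It is symmetric in these roots, so $f\in\R[x,y,z]$.

To bound the degree, give $\tau$ the weight $1/k$, and $y,z$ the weight $1$. The first summand of $S$ has weighted degree $k$. The second has weighted degree at most
\[1+\frac{k-1}{k}+(k-2)<k.\]
On the ball of radius $R\geq1$ in $\C^3$, the roots of $\varphi-x$ are $O(R^{1/k})$. So each factor of $f$ is $O(R^k)$ on that ball, and $\deg f\leq k^2$.

Next we find the solitary crossings; this works for all $\delta,\rho>0$. Consider a point $p=(x_0,y_0,0)$ with $(x_0,q(y_0))\in\mathcal N$. There are $\frac12k(k-1)(k^2-2)$ such points. By Lemma~\ref{lem:curve}(i), the roots of $\varphi-x$ are holomorphic functions $\tau_1(x),\dots,\tau_k(x)$ near $x_0$. We number them so that $\tau_1(x_0),\tau_2(x_0)$ is the pair from Lemma~\ref{lem:curve}(ii), and put $S_j=S(\tau_j(x),y,z)$. The value
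\[S_j(p)=\rho\bigl(q(y_0)-\psi(\tau_j(x_0))\bigr)\]
vanishes precisely for $j=1,2$. At real points near $p$ we have $S_2=\overline{S_1}$, and thus
\[f=G\cdot|S_1|^2,\]
where $G=S_3\cdots S_k$ is real-valued, analytic and non-zero. Define real analytic functions $u,v$ by $u+iv=\sqrt{|G|}\,S_1$, so that $f=\pm(u^2+v^2)$. The derivative
\[
\frac{\partial S_1}{\partial x}(p)=-\rho\,\frac{\psi'(\tau_1(x_0))}{\varphi'(\tau_1(x_0))}
\]
is non-real by Lemma~\ref{lem:curve}(iii), whereas $\frac{\partial S_1}{\partial y}(p)=\rho\,q'(y_0)$ is real and non-zero. These two numbers are linearly independent over $\R$. Hence $(u,v,z)$ are coordinates at $p$, and $p$ is a solitary crossing. This proves~(i).

The triple points lie near $(0,0,1)$. For $x$ near $0$, the roots of $\varphi-x$ are real analytic functions, again denoted by $\tau_j(x)$, with $\tau_j(0)=\alpha_j$. Write $(x,y,z)=(\delta x',\delta y',1+\delta z')$. Then $f=S_1\cdots S_k$, where now
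\[
S_j=\rho\bigl(q(\delta y')-\psi(\tau_j(\delta x'))\bigr)
+(1+\delta z')\sum_{i=1}^k e_i(\tau_j(\delta x'))\,P_i(x',y',z').
\]
As $(\delta,\rho)\to(0,0)$, the real analytic function $S_j$ converges to $P_j$, together with its first derivatives, uniformly on compact sets in the $(x',y',z')$--space.

Choose three planes from three different groups, say with indices $i,j,l$. At their common point, $P_i,P_j,P_l$ vanish and the other $k-3$ polynomials do not. Moreover, any three of the four differentials $dP_i,dP_j,dP_l,dz'$ are linearly independent there. By the implicit function theorem, for small $\delta$ and $\rho$ there is a nearby real point at which $S_1,\dots,S_k$ have the same properties. At this point, $z$ is close to $1$, and the coordinates
\[
u=S_i,\qquad v=S_j,\qquad w=\prod_{m\neq i,j}S_m
\]
exhibit it as a real triple point of $f$. Different choices of planes give different points, and there are $\binom k3(k-2)^3$ choices. This proves~(ii).
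\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $d\leq8$ we take the Fermat surface, whose real part is empty or a projective plane. Let $d\geq9$, and put $r=\sqrt d$ and $k=\lfloor r\rfloor\geq3$. Let $s$ and $t$ be the two numbers in Proposition~\ref{prop:singular}. Since $k>r-1$ and $k^2-2\geq k(k-1)$, we have
\begin{equation}\label{eq:st}
\begin{split}
2s&\geq(r-1)^2(r-2)^2\geq d^2-6d^{3/2},\\
6t&\geq(r-1)(r-2)(r-3)^4\geq d^3-15d^{5/2}.
\end{split}
\end{equation}
Proposition~\ref{prop:singular} and Lemma~\ref{lem:smoothing} provide a real polynomial $F_d$ of degree at most $d$ such that $z$ has at least $sd+t$ extrema and at least $2t$ non-real critical points on $F_d=0$.

We homogenise $F_d$ to a form of degree $d$ and perturb it slightly, so that it defines a nonsingular real surface $X\subset\PP^3$. Then we perturb the pencil of horizontal planes to a real Lefschetz pencil on $X$. Both steps are possible, because the required properties define non-empty Zariski open sets, which contain a dense set of real parameters. The critical points found above persist. The total number of critical points is the class $d(d-1)^2\leq d^3$ of $X$. Lemma~\ref{lem:pencil} and~\eqref{eq:st} give
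\[
\chi(\R X)\geq 2sd+4t-d^3\geq\frac23d^3-16d^{5/2}.
\]
By Harnack's inequality, a nonsingular real plane section of $X$ has at most $\frac12(d-1)(d-2)+1\leq\frac12d^2$ real components. Therefore Lemma~\ref{lem:pencil} also gives
\[
b_1(\R X)\leq d^3-sd-3t+d^2\leq\frac{21}{2}d^{5/2}+d^2\leq11d^{5/2}.\qedhere
\]
\end{proof}

\section{Real fibres and surfaces in other threefolds}\label{sec:threefold}

We derive Theorem~\ref{thm:threefold} by pulling back the polynomials $F_d$ along a map for which one fibre consists almost entirely of real points. Such a map comes from a divisor on a curve with mostly real points. The idea of using such divisors is familiar from Scheiderer's work on totally real divisors~\cite{S}; we only need an elementary version.

\begin{proof}[Proof of Theorem~\ref{thm:threefold}]
Write $\nu=L^3$, and let $X\in|dL|$ be nonsingular. The adjunction formula and Noether's formula give
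\[
c_2(X)=\nu d^3+O(d^2)\qquad\text{and}\qquad\chi(\mathcal O_X)=\tfrac16\nu d^3+O(d^2).
\]
By the Lefschetz hyperplane theorem, $h^{0,1}(X)=h^{0,1}(Y)$. Hence
\[
h^{1,1}(X)=c_2(X)-2\chi(\mathcal O_X)+2h^{0,1}(X)=\tfrac23\nu d^3+O(d^2).
\]
In view of the Comessatti inequality, it suffices to show that the lower limit of $\max_X\chi(\R X)/d^3$ is at least $\frac23\nu$.

Fix $c$ such that $cL$ is very ample. Take two real sections of $cL$ that vanish at a real point of $Y$, with independent differentials, and perturb them generically. By Bertini's theorem, we obtain real sections $\theta_1,\theta_2$ that vanish transversally along a nonsingular connected curve $C$ with $\R C\neq\emptyset$. Let $g$ be the genus of $C$, and let $\theta_0$ be a real section of $cL$ that does not vanish identically on $C$.

Let $m$ be a large integer. The restriction of $mcL$ to $C$ has degree $mc^3\nu$. Let $D$ be a divisor on $C$ consisting of $mc^3\nu-2g$ distinct real points at which $\theta_0\neq0$. Then $mcL|_C-D$ has degree $2g$, so it is base point free, and a general real section of it is non-zero at all points of $D$. Thus $mcL|_C$ has a real section with a simple zero at every point of $D$. By Serre's vanishing theorem, it extends to a real section $\theta_3$ of $mcL$ on $Y$. The functions
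\[
\xi_1=\theta_1/\theta_0,\qquad\xi_2=\theta_2/\theta_0,\qquad\xi_3=\theta_3/\theta_0^m
\]
are real local coordinates centred at each point of $D$. Let $Q$ be a real polynomial of degree $m$ with $m$ simple real roots, all sufficiently close to $0$. Then the map
\[
\pi=\bigl(Q(\xi_1),Q(\xi_2),\xi_3\bigr)\colon\ Y\setminus\{\theta_0=0\}\longrightarrow\C^3
\]
has at least
\[M=m^2(mc^3\nu-2g)\]
real zeros at which it is a local biholomorphism. We fix $M$ such zeros. A small ball $B\subset\C^3$ around the origin has $M$ disjoint lifts around them, and $\pi$ identifies each lift with $B$, compatibly with conjugation. Note that every component of $\pi$ is the quotient of a real section of $mcL$ by $\theta_0^m$.

We now keep $m$ fixed and let $d$ grow. Choose $j_0$ such that $jL$ is very ample for all $j\geq j_0$, and write $d=mcn+j$ with $j_0\leq j<j_0+mc$. Let $\theta$ be a real section of $jL$ that is non-zero at the $M$ chosen points. After shrinking $B$, it has no zeros on the lifts of $B$. Take the polynomial $F_n$ from the proof of Theorem~\ref{thm:main}, with its numbers $s$ and $t$. After composing $F_n$ with a real dilation, we may assume that its $sn+t$ extrema and $2t$ non-real critical points lie in $B$. The product
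\[\theta\cdot\theta_0^{mn}\cdot(F_n\circ\pi)\]
is a real section of $dL$. On its zero set, the function $\xi_3$ has at least $M(sn+t)$ extrema and at least $2Mt$ non-real critical points.

As before, we perturb this section so that it defines a nonsingular real surface $X\in|dL|$. We then perturb the pencil spanned by $\theta_3$ and $\theta_0^m$ in $|mcL|$ to a real Lefschetz pencil on $X$. This pencil has $\beta=O(d)$ base points, and its members have genus $\gamma=O(d^2)$. So its number of critical points is
\[
N=c_2(X)+\beta+4\gamma-4=\nu d^3+O(d^2).
\]
By Lemma~\ref{lem:pencil} and by~\eqref{eq:st}, applied in degree $n$,
\[
\chi(\R X)\geq M(2sn+4t)-N\geq M\Bigl(\frac53n^3-16n^{5/2}\Bigr)-\nu d^3-O(d^2).
\]
Since $n/d$ converges to $1/(mc)$, we find
\[
\liminf_{d\to\infty}\ \max_X\frac{\chi(\R X)}{d^3}
\geq\frac{5M}{3m^3c^3}-\nu=\frac23\nu-\frac{10g}{3mc^3}.
\]
The numbers $g$ and $c$ do not depend on $m$, which can be taken arbitrarily large.
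\end{proof}

\section{Intermediate values and index of gradient fields}\label{sec:values}

We end with two consequences of Theorem~\ref{thm:main}. A generic path between two nonsingular real forms of degree $d$ in four variables crosses the discriminant finitely many times. At each crossing, the surface has a single node, which is therefore real, and the real part undergoes a Morse modification. This changes the Euler characteristic by $\pm2$. So the Euler characteristics in degree $d$ form an arithmetic progression with difference two. By Viro's theorem~\cite{V}, its smallest term is $2-h(d)$, which has the parity of $d$. Theorem~\ref{thm:main} now shows that almost all values permitted by~\eqref{eq:PO} and by parity occur.

\begin{corollary}
Every integer $\chi\equiv d\pmod 2$ with
\[2-h(d)\leq\chi\leq\frac23d^3-16d^{5/2}\]
is the Euler characteristic of the real part of a nonsingular real surface of degree $d$ in $\PP^3$.\qed
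\end{corollary}

Arnold interpreted~\eqref{eq:PO} as a bound on the index of a vector field~\cite{A}. If $X$ is defined by a form $F$, then the gradient of $F$ has index $1-\chi(\R X)$ at the origin of $\R^4$, and~\eqref{eq:PO} says that this index has absolute value at most $h(d)-1$. Khovanskii proved that the bound is sharp among all homogeneous vector fields of degree $d-1$~\cite{K}. For general fields the sign of the index is immaterial, since one can negate a component. For gradient fields it matters: in two variables, their index is never greater than one. In four variables, Viro's surfaces attain the positive bound, and Theorem~\ref{thm:main} settles the negative one asymptotically.

\begin{corollary}
The smallest index at the origin of the gradient of a nonsingular real form of degree $d$ in four variables is $-\frac23d^3+O(d^{5/2})$.\qed
\end{corollary}

Our method does not decide for which individual degrees $d\geq5$ the value $h(d)$ itself is attained, nor whether the error term can be reduced to $O(d^2)$. It also does not settle the corresponding question for hypersurfaces of higher dimension.

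\end{document}
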